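\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\OP}{\mathbb{O}P}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\Ogroup}{\operatorname{O}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Almost positive curvature on squares of rank one symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

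\begin{abstract}
We prove that, for every simply connected compact rank one symmetric space $N$, the product $N\times N$ admits a metric of non-negative sectional curvature which is positively curved on an open dense set. This covers $S^n\times S^n$, $\CP^n\times\CP^n$, $\HP^n\times\HP^n$ and $\OP^2\times\OP^2$. The metrics are second order perturbations of cohomogeneity one metrics, and we determine all their flat planes. The construction descends to $S^n\times\RP^n$, which for odd $n$ carries no metric of positive curvature.
\end{abstract}

\section{Introduction}

The search for manifolds of positive sectional curvature has long been guided by a conjecture of Hopf, according to which $S^2\times S^2$ should carry no such metric. Its usual generalisations make the same prediction for all products and for all compact symmetric spaces of higher rank. In 2026 the conjecture was disproved by Brendle and Hung \cite{BH}, and Guo, Fang and Lu then found positively curved metrics on $S^2\times S^3$ and $S^3\times S^3$ \cite{GFL1,GFL2}. These results raise the question of whether the phenomenon is confined to low dimensions.

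The question can also be asked for a slightly weaker condition. A metric is \emph{almost positively curved} if there is an open dense set of points at which every plane has positive curvature. Examples include the unit tangent bundle of $S^4$ \cite{PW}, the Gromoll--Meyer sphere \cite{EK}, the infinite families of Wilking \cite{Wi} and certain quotients of Wallach spaces \cite{GL}. Wilking's list contains the products $S^2\times S^3$ and $S^6\times S^7$, and DeVito and Nance added the Grassmannian of oriented planes in $\R^7$ \cite{DN}. To our knowledge, only finitely many simply connected products, and only finitely many simply connected symmetric spaces of higher rank, were known to be almost positively curved.

Cohomogeneity one manifolds are a natural place to look for more. Daura Serrano and Lawn \cite{DL} have recently determined their spin structures from the isotropy data, and they name positive and non-negative curvature among the main reasons for studying these spaces. If $N$ is a compact rank one symmetric space, the diagonal action on $N\times N$ has cohomogeneity one and is of Type (2) in their terminology. By Verdiani's classification \cite{Ve}, no invariant metric on it is positively curved. The aim of this paper is to show that a small perturbation of an invariant metric, which breaks the symmetry, removes the flat planes at almost every point. We prove the following (Theorem \ref{main} and Section \ref{sec:examples}):
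\begin{itemize}
\item For every simply connected compact rank one symmetric space $N$, the product $N\times N$ admits an almost positively curved metric.
\item For every $n\geq2$, so does $S^n\times\RP^n$. For odd $n$ this manifold is even-dimensional, orientable and not simply connected, so Synge's theorem fails for almost positive curvature.
\item The metric on $S^n\times S^n$ can be chosen $\Ogroup(n)$-invariant. In particular, the Hsiang--Kleiner theorem fails for almost positive curvature.
\end{itemize}
We do not obtain strictly positive curvature, and we leave open whether $N\times N$ admits it when $\dim N\geq4$.

In Section~2 we introduce the initial metric, a deformation of the product in the sense of Cheeger \cite{Ch}. For $S^2\times S^2$ such metrics were studied by M\"uter \cite{Mu}. Its flat planes are tangent to totally geodesic flat tori of two kinds. Those of the first kind sweep out the whole manifold, while those of the second kind lie in finitely many orbits.

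In Section~3 we study how curvature changes near these tori. It is classical that the first variation has mean zero on each torus \cite{BDS,St}, so one has to work at second order. There the second fundamental form of a torus produces a gain and its Codazzi tensor produces a loss, much as in the criterion of Chaves, Derdzi\'nski and Rigas for connection metrics \cite{CDR}. The idea of perturbing a Cheeger deformation to higher order is, as we understand it, the one behind \cite{BH}. No result of that paper is used here.

In Section~4 we treat $S^d\times S^d$ with a small second factor. We write down a perturbation whose gain exceeds its loss, and modify it so that it does not disturb the tori of the second kind. In Section~5 we transplant this perturbation to $N\times N$ along the projective lines of $N$ and prove the main theorem. We conclude in Section~6 with examples.

\section{Preliminaries on cohomogeneity one metrics on $N\times N$}

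\subsection{Rank one symmetric spaces}

Let $N$ be a simply connected compact rank one symmetric space, scaled so that the maximum of its curvature is $1$. Let $G$ be the identity component of its isometry group. We use the following standard facts; see \cite[Chapter 3]{Be}.
\begin{itemize}
\item[(F1)] $G$ is transitive on unit tangent vectors. All geodesics are closed of length $2\pi$, the diameter is $\pi$, and two points at distance in $(0,\pi)$ lie on a unique closed geodesic.
\item[(F2)] Two distinct points lie on a unique \emph{line} $\ell$, which depends smoothly on them. A line is a totally geodesic unit sphere $S^d$. It is $N$ itself if $N$ is a sphere, and a projective line, with $d=2,4$ or $8$, otherwise. Every geodesic lies in a line. For a unit vector $X\in T\ell$, the operator $R(\cdot,X)X$ equals $1$ on $X^\perp\cap T\ell$ and $\frac14$ on $(T\ell)^\perp$. Some isometry $r_\ell$ fixes $\ell$ pointwise and acts as $-1$ on $(T\ell)^\perp$.
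\item[(F3)] The standard embedding of $N$ in Euclidean space maps each line onto a round sphere. Hence a height function $\varphi$ of this embedding restricts on $\ell\cong S^d\subset\R^{d+1}$ to a constant plus $\ip{e}{\cdot}$, where $e=e(\ell)\in\R^{d+1}$, and every $e$ occurs for some $\varphi$. The function $c(x,y)=\cos\dist(x,y)$ is smooth on $N\times N$.
\end{itemize}
Give $\mathfrak g$ the standard invariant inner product for which $G\to N$ is a Riemannian submersion. For $X\in T_xN$, let $\mu(X)\in\mathfrak g$ be the infinitesimal transvection with value $X$ at $x$. Then $|\mu(X)|=|X|$, and $\ip{\mu(X)}{u}=\ip{X}{u(x)}$ for $u\in\mathfrak g$. On a sphere $\mu(X)=x\wedge X$, where $(v\wedge w)z=\ip vzw-\ip wzv$.

Set $M=N\times N$. A point $(x,y)$ is \emph{regular} if $0<\dist(x,y)<\pi$. The regular set is foliated by the tori $C\times C$, where $C$ is a closed geodesic, and we denote the tangent bundle of this foliation by $T$. On $C\times C$ we use arc length parameters $\alpha$ for $x$ and $\beta$ for $y$, with unit tangent vectors $x'$ and $y'$. We put
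\[
\tau=\beta-\alpha,\qquad s=\sin\tau,\qquad\text{so that}\quad c=\cos\tau .
\]
At a regular point we orient $C$ so that $\tau\in(0,\pi)$, and define
\[
\sigma_1=\ip{dx}{x'},\qquad\sigma_2=\ip{dy}{y'},\qquad\nu=\ker\sigma_1\cap\ker\sigma_2 .
\]
Thus $TM=T\oplus\nu$ over the regular set. The part of a symmetric $2$-tensor which pairs $T$ with $\nu$ is called its \emph{mixed part}. Off the diagonal, $\Pi$ denotes the factorwise orthogonal projection of $TM$ onto $T(\ell\times\ell)$, where $\ell$ is the line through $x$ and $y$.

\subsection{The initial metric and its flat planes}

We identify covectors on $M$ with pairs $\zeta=(X,Y)$ of tangent vectors of $N$, and write $\mu(\zeta)=\mu(X)+\mu(Y)$. For $b>0$, let $g$ be the metric whose dual is
\begin{equation}\label{cometric}
|\zeta|^2=|X|^2+b|Y|^2+|\mu(X)+\mu(Y)|^2 .
\end{equation}
If the second factor is scaled by $b^{-1/2}$, then
\begin{equation}\label{submersion}
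N\times N\times G\longrightarrow (M,g),\qquad(x,y,a)\longmapsto(ax,ay)
\end{equation}
is a Riemannian submersion. Hence O'Neill's formula \cite{ON} gives, for $\zeta_j=(X_j,Y_j)$,
\begin{equation}\label{oneill}
R(\zeta_1,\zeta_2,\zeta_2,\zeta_1)\geq R_N(X_1,X_2,X_2,X_1)+b^3R_N(Y_1,Y_2,Y_2,Y_1)+\tfrac14\big|[\mu(\zeta_1),\mu(\zeta_2)]\big|^2 .
\end{equation}
All isometries of $N$, acting diagonally, preserve $g$. In particular $\ell\times\ell$ is totally geodesic, being a component of the fixed set of $r_\ell$. Its induced metric is the metric \eqref{cometric} of $S^d\times S^d$.

The bundles $T$ and $\nu$ are $g$-orthogonal. The vector fields dual to $\sigma_1$ and $\sigma_2$ are
\begin{equation}\label{Tj}
T_1=2\partial_\alpha+\partial_\beta,\qquad T_2=\partial_\alpha+(b+1)\partial_\beta .
\end{equation}
They satisfy $T_1\tau=-1$, $T_2\tau=b$ and $|T_1\wedge T_2|^2=2b+1$.

Let $\Gr$ be the Grassmann bundle of $2$-planes in $TM$, let $k_0\colon\Gr\to[0,\infty)$ be the sectional curvature of $g$, and let $Z=k_0^{-1}(0)$.

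\begin{proposition}\label{flats}
The set $Z$ is a disjoint union $Z_1\sqcup Z_2$ of closed submanifolds, and $k_0$ is bounded below by a positive multiple of $\dist(\cdot,Z)^2$. It consists of the tangent planes of totally geodesic flat tori. Moreover:
\begin{itemize}
\item[(1)] The tori of $Z_1$ are the tori $C\times C$.
\item[(2)] There is a finite set $\Lambda\subset[-1,1)$ such that $c$ is constant on each torus of $Z_2$, with value in $\Lambda$. The torus is tangent to $\nu$ if this value is not $-1$, and to $\ker\Pi$ if it is $-1$.
\end{itemize}
\end{proposition}

\begin{proof}
The first two terms in \eqref{oneill} vanish exactly on the planes spanned by covectors $(X,0)$ and $(0,Y)$, and their sum is non-degenerate transversally to these. On such a plane, with $X$ and $Y$ of unit length, the third term is $\frac14|[u_1,u_2]|^2$, where $u_1=\mu(X)$ and $u_2=\mu(Y)$. By (F1), $\mu$ is a submersion from the unit tangent bundle onto an adjoint orbit $\mathcal O$.

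Let $(u_1,u_2)\in\mathcal O\times\mathcal O$ be a commuting pair. Modulo the diagonal action, a tangent vector at this pair has the form $(0,[w,u_2])$. It lies in the kernel of the linearised bracket if and only if $\ad_{u_1}\ad_{u_2}w=0$. As $\ad_{u_1}$ and $\ad_{u_2}$ are commuting skew operators, this means that $w\in\ker\ad_{u_1}+\ker\ad_{u_2}$. So the kernel is the tangent space of the $G$-orbit of the pair. Hence the commuting pairs form finitely many orbits, and the right hand side of \eqref{oneill} vanishes non-degenerately along a closed submanifold of $\Gr$.

We now show that the planes of this submanifold are flat. Let $C_1$ and $C_2$ be the geodesics tangent to $X$ and $Y$. The unit vectors with $\mu=u_1$ form an orbit of the centraliser of $u_1$, which is connected. Since $N$ has rank one, they are the positive unit tangent vectors of $C_1$. Therefore $u_2$ preserves $C_1$ and moves it with speed $\omega=\ip{u_1}{u_2}$. The same holds with the indices exchanged.

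The geodesic flow of \eqref{cometric} moves $(x,X)$ along the Killing field $2u_1+u_2$, and $(y,Y)$ along $u_1+(b+1)u_2$. This remains true if $X$ and $Y$, and with them $u_1$ and $u_2$, are rescaled. So every geodesic with initial covector in our plane stays in $C_1\times C_2$. This torus is therefore totally geodesic and tangent to the plane. It is flat, because its metric has constant coefficients in arc length parameters.

If $u_1=\pm u_2$, then $C_1=C_2$. These pairs give $Z_1$, and the others give $Z_2$. For the others $|\omega|<1$, so the flows of $u_1$ and $u_2$ act transitively on $C_1\times C_2$, and $c$ is constant there. Only finitely many values occur, since there are finitely many orbits of pairs. The value $1$ does not occur, since commuting transvections at one point are proportional. Finally, by the first variation formula, $X$ and $Y$ are orthogonal to all shortest geodesics from $x$ to $y$. When $c=-1$ these geodesics fill the line through $x$ and $y$. This proves (2).
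\end{proof}

Note that the projection $Z_1\to M$ is a diffeomorphism over the regular set.

\section{Perturbations of the metric near flat tori}

\subsection{The second order invariant}

Let $h$ be a symmetric $2$-tensor on $M$ and let $k_\eps\colon\Gr\to\R$ be the sectional curvature of $g+\eps h$. Denote by $\kappa_1(h)$ the restriction of $\partial_\eps k_\eps|_{\eps=0}$ to $Z_1$. By the Gauss equation, $\kappa_1(h)$ is the first variation of the Gauss curvature of the tori $C\times C$. By the Gauss--Bonnet theorem it has mean zero on each of them.

We call $h$ \emph{admissible} if $\kappa_1(h)=0$. In this case, let $z(\eps)$ be a curve in $\Gr$ with $z(0)=z\in Z_1$ and initial velocity $w$. Then
\[
k_\eps(z(\eps))=\eps^2\big(\tfrac12\ddot k(z)+d\dot k(w)+\tfrac12\operatorname{Hess}k_0(w,w)\big)+O(\eps^3),
\]
where dots are derivatives at $\eps=0$. The bracket does not change if a vector tangent to $Z_1$ is added to $w$. We define $\kappa_2(h)(z)$ to be its minimum over $w$. By Proposition \ref{flats}, this is a smooth function on $Z_1$.

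\begin{lemma}\label{reduction}
Let $h$ be admissible and let $g_\eps=g+\eps h+\eps^2h'$. Fix a small tubular neighbourhood of $Z_1$. For small $\eps$, the curvature of $g_\eps$ has a unique minimum point in the normal disk over each $z\in Z_1$. The minimum value $m_\eps(z)$ is smooth in $(\eps,z)$, and
\[
m_\eps=\eps^2\big(\kappa_2(h)+\kappa_1(h')\big)+O(\eps^3).
\]
If $z$ is a critical point of the curvature of $g_\eps$ with value zero, then $z$ is this minimum point, and $m_\eps$ and $dm_\eps$ vanish at $z$.
\end{lemma}

\begin{proof}
For small $\eps$ the curvature is strictly convex on each normal disk. The assertions follow from the implicit function theorem and the expansion above.
\end{proof}

\begin{lemma}\label{gauge}
If $h$ is admissible and $W$ is a smooth vector field on $M$, then $h+L_Wg$ is admissible. Moreover, $\kappa_2(h+L_Wg)$ and $\kappa_2(h)$ have the same mean on each torus $C\times C$.
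\end{lemma}

\begin{proof}
The pullback of $g+\eps h$ by the time $\eps$ flow of $W$ has the form $g+\eps(h+L_Wg)+\eps^2h'+O(\eps^3)$. The induced flow on $\Gr$ permutes the curves $z(\eps)$ through a given $z\in Z_1$. Hence $h+L_Wg$ is admissible and $\kappa_2(h+L_Wg)+\kappa_1(h')=\kappa_2(h)$. The term $\kappa_1(h')$ has mean zero.
\end{proof}

\subsection{A formula at regular points}

Let $\II$ be the first variation of the second fundamental form of the tori $C\times C$, and write $\II_{jk}=\II(T_j,T_k)$. Let $\nabla_j$ be the normal connection of $g$ in the direction $T_j$, and put
\[
\mathcal C_1=\nabla_1\II_{22}-\nabla_2\II_{12},\qquad\mathcal C_2=\nabla_2\II_{11}-\nabla_1\II_{12}.
\]
For $w=(w_1,w_2)\in\nu\oplus\nu$, let $H(w)$ be the quadratic part of $R(T_1+w_1,T_2+w_2,T_2+w_2,T_1+w_1)$. Let $D_j$ be the Lie derivative along $T_j$ of covector fields which annihilate $T$. This is the flat connection whose parallel sections are the pullbacks from the space of tori.

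\begin{lemma}\label{formula}
Let $h$ be admissible. At regular points,
\[
(2b+1)\big(\kappa_2(h)-K_2\big)=|\II_{12}|^2-\ip{\II_{11}}{\II_{22}}+\min_w\big(2\ip{\mathcal C_1}{w_1}+2\ip{\mathcal C_2}{w_2}+H(w)\big).
\]
Here $K_2$ has mean zero on each torus, and $K_2=0$ if $h$ vanishes on $T\times T$. Suppose that $h$ vanishes on $T\times T$, or that $N$ is a sphere. Then, with $\theta_j=h(T_j,\cdot)|_\nu$,
\begin{equation}\label{II}
2\,\II_{jk}=D_j\theta_k+D_k\theta_j-d\big(h(T_j,T_k)\big)|_\nu .
\end{equation}
\end{lemma}

\begin{proof}
At a regular point, the tilts $w$ of the plane $T$ span a complement to $TZ_1$. So it suffices to minimise over them. The Gauss curvature of a torus in the metric $g+\eps h$ is $\eps^2K_2+O(\eps^3)$, and $K_2$ has mean zero by the Gauss--Bonnet theorem. The Gauss equation gives the terms independent of $w$. The Codazzi equation gives the terms linear in $w$.

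For a section $V$ of $\nu$, the linearised Koszul formula reads
\[
2\ip{\II_{jk}}{V}=T_j\,h(T_k,V)-h(T_k,[T_j,V])+T_k\,h(T_j,V)-h(T_j,[T_k,V])-V\,h(T_j,T_k).
\]
This is \eqref{II}, provided that the $T$-components of the brackets do not contribute. That is clear if $h$ vanishes on $T\times T$. On a sphere, the reflection in the plane of $C$ shows that $d\sigma_i(T,\nu)=0$, so the brackets lie in $\nu$.
\end{proof}

\subsection{Perturbations which preserve a torus}

Let $\Sigma$ be a piece of one of the tori of Proposition \ref{flats}. We say that a symmetric $2$-tensor $\gamma$ is \emph{negligible along $\Sigma$} if its pullback to $\Sigma_t$ is $O(t^2)$ for every smooth deformation $\Sigma_t$ of $\Sigma$. A product is negligible if two of its factors, which may be functions or $1$-forms, pull back to zero on $\Sigma$. A positive semidefinite tensor which pulls back to zero on $\Sigma$ is also negligible.

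\begin{lemma}\label{negligible}
If $\gamma$ is negligible along $\Sigma$ and $g+\gamma$ is a metric, then the tangent planes of $\Sigma$ are critical points, with value zero, of the sectional curvature of $g+\gamma$.
\end{lemma}

\begin{proof}
The metrics induced on $\Sigma_t$ by $g$ and by $g+\gamma$ agree up to $O(t^2)$. Let $V$ be a variation field which is normal for $g+\gamma$, and let $V^\top$ be its tangential part for $g$. Comparing first variations gives $-2(g+\gamma)(\II',V)=L_{V^\top}(g|_\Sigma)$, where $\II'$ is the second fundamental form for $g+\gamma$. The left hand side is tensorial in $V$. This forces $V^\top=0$, and hence $\II'=0$.

So the second fundamental form of $\Sigma_t$ is $O(t)$ for both metrics. By the Gauss equation, the two sectional curvatures agree on $T\Sigma_t$ up to $O(t^2)$. The curvature of $g$ is $O(t^2)$ there, because $k_0\geq0$. Every tangent vector of $\Gr$ at a tangent plane of $\Sigma$ arises from some deformation, and the lemma follows.
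\end{proof}

\section{Perturbations on products of spheres}

In this section $N=S^d\subset\R^{d+1}$ with $d\geq2$. We use the letter $C$ also for the plane spanned by a great circle. For $e\in\R^{d+1}$, we denote by $e^\perp$ its component in $C^\perp$. It is constant on each torus $C\times C$. We write $x_1=x$ and $x_2=y$, and we regard symmetric tensors as quadratic forms.

\begin{theorem}\label{sphere}
Let $b$ be sufficiently large and let $\Lambda'\subset(-1,1)$ be finite. There are smooth symmetric $2$-tensors $h_e$ on $S^d\times S^d$, depending linearly and $\Ogroup(d+1)$-equivariantly on $e\in\R^{d+1}$, with the following properties.
\begin{itemize}
\item[(1)] $h_e$ vanishes on $T\times T$, and its mixed part is
\begin{equation}\label{mixed}
s\sum_{i,j=1}^2a_{ij}(c)\,\sigma_i\,\ip{e^\perp}{dx_j},
\end{equation}
where the functions $a_{ij}$ are smooth on $[-1,1]$ and vanish on $\Lambda'$.
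\item[(2)] $\kappa_2(h_e)=f(\tau)|e^\perp|^2$, where $f$ is smooth, even and $2\pi$-periodic, and its mean $\bar f$ is positive.
\end{itemize}
\end{theorem}

To prove the theorem we need the connections $D$ and $\nabla$ explicitly. A covector annihilating $T$ is a pair $(P,Q)$ of vectors in $C^\perp$. By \eqref{cometric}, its squared norm is
\begin{equation}\label{normalnorm}
|P|^2+b|Q|^2+|x\wedge P+y\wedge Q|^2=2|P|^2+2c\ip PQ+(b+1)|Q|^2 .
\end{equation}
For scalar functions $P,Q$ of $\tau$, we abbreviate the covector field $(Pe^\perp,Qe^\perp)$ to $(P,Q)$. Similarly, $[p,q]$ denotes the section $(pe^\perp,qe^\perp)$ of $\nu$. Put $\alpha_j=T_j\alpha$ and $\beta_j=T_j\beta$; their values are given by \eqref{Tj}.

\begin{lemma}\label{connections}
We have
\begin{align*}
D_j(P,Q)&=\Big(T_jP-\frac{\alpha_jcP+\beta_jQ}{s},\ T_jQ+\frac{\alpha_jP+\beta_jcQ}{s}\Big),\\
\nabla_j(P,Q)&=\big[\,2T_jP+c\,T_jQ-(\beta_j-\tfrac12)sQ,\ (b+1)T_jQ+c\,T_jP+(\alpha_j-\tfrac12)sP\,\big],
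\end{align*}
where the second expression is the vector dual to the covariant derivative.
\end{lemma}

\begin{proof}
Identify $C$ with $\C$, so that $x=\exp(i\alpha)$ and $y=\exp(i\beta)$. Let $m=Px+Qy$. A variation $A\in\operatorname{Hom}(C,C^\perp)$ of the plane moves $(x,y)$ by $(Ax,Ay)$, and the covector takes the value $\ip{Am}{e^\perp}$ on it. So $D_j$ is the ordinary derivative of $m$. The first formula follows from $ix=(y-cx)/s$ and $iy=(cy-x)/s$.

For the second formula we use the submersion \eqref{submersion}. Along the horizontal lift of an integral curve of $T_j$, the group component rotates $C$ with unit speed. The lifted covector has components $Pe^\perp$, $Qe^\perp$ and $m\wedge e^\perp$, the last one in the right trivialisation. In that trivialisation the covariant derivative along a curve $a(t)$ in $G$ is $\frac d{dt}-\frac12\ad_{\dot aa^{-1}}$. Hence, for $|e^\perp|=1$,
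\[
\ip{\nabla_j(P,Q)}{(\tilde P,\tilde Q)}=(T_jP)\tilde P+b(T_jQ)\tilde Q+\operatorname{Re}\Big(\big(T_jm-\tfrac i2m\big)\overline{\tilde m}\Big).
\]
Taking $(\tilde P,\tilde Q)=(1,0)$ and $(0,1)$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
\textbf{Part 1: The perturbation.} Let $\varphi(x)=\ip ex$. Define a smooth tensor $h^{(1)}$ by its value on the vector dual to the covector $(X,Y)$, namely
\[
-\varphi(x)\big(2\ip{x\wedge X}{y\wedge Y}+|Y|^2\big).
\]
It has no mixed part, and
\[
h^{(1)}(T_1,T_1)=0,\qquad h^{(1)}(T_1,T_2)=h^{(1)}(T_2,T_2)=-\varphi .
\]
The smooth vector field $W_0=(0,(x\wedge e)y)$ has $T$-component $(\partial_\alpha\varphi)\partial_\beta$. Since $\partial_\alpha^2\varphi=-\varphi$, we find from \eqref{Tj} that
\begin{equation}\label{puregauge}
h^{(1)}=\tfrac12L_{W_0}g\qquad\text{on }T\times T.
\end{equation}
So $h^{(1)}$ is admissible. By \eqref{II}, it has $\II_{11}=0$ and $\II_{12}=\II_{22}=(\frac12,0)$.

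Next consider the smooth $\R^{d+1}$-valued $1$-form $\vartheta=dy-\frac12(x\wedge dx)y$. It satisfies $\vartheta(T_1)=0$ and $\vartheta(T_2)=(b+\frac12)y'$, and it sends $(p,q)\in\nu$ to $q-\frac c2p$. Put
\[
\rho=\frac{3}{2b},\qquad h^{(2)}=\frac{4\rho}{2b+1}\,\ip{y\wedge\vartheta\wedge x}{y\wedge\vartheta\wedge e}.
\]
If $\vartheta=\xi y'+v$ with $v\in C^\perp$, the inner product equals $s\xi\ip v{e^\perp}$ plus a term quadratic in $v$. Therefore $h^{(2)}$ vanishes on $T\times T$, and it has $\theta_1=0$ and $\theta_2=\rho s(-\frac c2,1)$. Lemma \ref{connections} gives
\[
D_1\theta_2=\rho\big(2c^2-\tfrac32,\,-c\big),\qquad D_2\theta_2=\rho\big(-(b-\tfrac12)c^2-\tfrac b2-1,\,(2b+\tfrac12)c\big).
\]
Hence the admissible tensor $h^0=h^{(1)}+h^{(2)}$ has $\II_{11}=0$ and
\begin{align*}
\II_{12}&=\big(\tfrac12+\rho(c^2-\tfrac34),\,-\tfrac12\rho c\big),\\
\II_{22}&=\big(\tfrac12-\rho\big((b-\tfrac12)c^2+\tfrac b2+1\big),\,\rho(2b+\tfrac12)c\big).
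\end{align*}

\textbf{Part 2: The gain exceeds the loss.} In this part $O(\cdot)$ refers to $b\to\infty$, uniformly in $\tau$. By \eqref{normalnorm},
\[
|\II_{12}|^2-\ip{\II_{11}}{\II_{22}}=\big(\tfrac12+O(b^{-1})\big)|e^\perp|^2 .
\]
By Lemma \ref{connections},
\begin{align*}
\nabla_1\II_{22}&=\big[\rho sc(-3b+\tfrac94),\ O(b)\big],\\
\nabla_2\II_{12}&=\big[\rho sc(-3b+\tfrac14),\ O(b)\big],\\
\nabla_1\II_{12}&=\big[\tfrac{15}4\rho sc,\ s(\tfrac34-\tfrac12b\rho)+\rho s(\tfrac72c^2-\tfrac{13}8)\big].
\end{align*}
Our choice of $\rho$ makes $\frac34-\frac12b\rho$ vanish. Thus
\[
\mathcal C_1=\big[s\,O(b^{-1}),\ O(b)\big],\qquad\mathcal C_2=\big[s\,O(b^{-1}),\ s\,O(b^{-1})\big].
\]

Let $w_j$ be dual to $(P_j,Q_j)$, with $P_j,Q_j\in C^\perp$. Put $U=P_1-P_2$ and $V=Q_1-Q_2$. We apply \eqref{oneill} to $\zeta_1=(x'+P_1,Q_1)$ and $\zeta_2=(P_2,y'+Q_2)$ and compare quadratic parts. This gives
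\[
H(w)\geq|P_2|^2+b^3|Q_1|^2+\tfrac14|x\wedge U+y\wedge V|^2\geq|P_2|^2+b^3|Q_1|^2+\tfrac18s^2\big(|U|^2+|V|^2\big).
\]
Substituting $P_1=P_2+U$ and $Q_2=Q_1-V$, we obtain
\begin{align*}
\big|\ip{\mathcal C_1}{w_1}+\ip{\mathcal C_2}{w_2}\big|&\leq\Big(O(b^{-1})\big(|P_2|+s|U|+s|V|\big)+O(b)|Q_1|\Big)|e^\perp|\\
&\leq O(b^{-1/2})\sqrt{H(w)}\,|e^\perp| .
\end{align*}
So the minimum in Lemma \ref{formula} is at least $-O(b^{-1})|e^\perp|^2$. We fix $b$ so large that
\[
(2b+1)\big(\kappa_2(h^0)-K_2\big)\geq\tfrac14|e^\perp|^2 .
\]
Regular points have full measure in each torus. Consequently the mean of $\kappa_2(h^0)$ on a torus is at least $|e^\perp|^2/(8b+4)$.

\textbf{Part 3: Change of gauge.} We look for $h_e$ in the form
\[
h_e=h^0-\tfrac12L_{W_0}g+L_Wg,\qquad W=\big(n_1(c)e^\perp,\,n_2(c)e^\perp\big),
\]
with $n_1$ and $n_2$ compactly supported in $(-1,1)$. The field $W$ is smooth and normal to the totally geodesic tori. By \eqref{puregauge}, $h_e$ therefore vanishes on $T\times T$.

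The stabiliser of $(x,y)$ acts on $C^\perp$ as the full orthogonal group. By equivariance, the mixed part of $h_e$ is thus a combination of the forms $\sigma_i\ip{e^\perp}{dx_j}$, with coefficients depending only on $\tau$. Evaluating along a whole torus shows that these coefficients are smooth and $2\pi$-periodic. A reflection of $C$ shows that they are odd. So the mixed part has the form \eqref{mixed} with smooth $a_{ij}$.

We must arrange that the $a_{ij}$ vanish at a given $c_0\in\Lambda'$. The level set $\{c=c_0\}$ is the Stiefel manifold of the orthonormal pairs $(x,x')$, and $W$ is tangent to it. On it put
\[
\sigma=\ip{dx}{x'},\qquad p_1=dx-\sigma x',\qquad p_2=dx'+\sigma x,\qquad p=(p_1,p_2).
\]
The vector $E=\partial_\alpha+\partial_\beta$ is tangent to the level set, with $\sigma(E)=1$ and $p(E)=0$. The induced metric is $\lambda\sigma^2+g_\nu(p,p)$, where $\lambda=g(E,E)=(b+1)/(2b+1)$. Since $|c_0|<1$, we have
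\[
|P|^2+b|Q|^2>\frac b{b+1}\,|x\wedge P+y\wedge Q|^2\qquad\text{for }(P,Q)\neq0 .
\]
By \eqref{normalnorm} and duality, this says that $\lambda|p|^2-g_\nu(p,p)$ is positive definite.

Suppose that $W$ moves $(x,x')$ by $(f_1e^\perp,f_2e^\perp)$, and put $v=(f_2e^\perp,-f_1e^\perp)$. Differentiating gives $L_W\sigma=\ip vp$ and $(L_Wp)(E)=-v$. Hence
\[
(L_Wg)(E,\cdot)|_\nu=\lambda\ip vp-g_\nu(v,p).
\]
So the values $n_1(c_0),n_2(c_0)$ can be chosen to make $h_e(E,\cdot)|_\nu$ vanish on the level set. The derivatives $n_j'(c_0)$ do not enter this expression, because $Ec=0$. They contribute $s\,g\big((n_1'e^\perp,n_2'e^\perp),\cdot\big)$ to $h_e(T_1,\cdot)|_\nu$, so they can be chosen to make this vanish too. Doing so for each $c_0\in\Lambda'$ proves (1).

For $h_e$ we have $K_2=0$, and $\II_{jk}$ and $\mathcal C_j$ are functions of $\tau$ times $e^\perp$. The form $H$ is invariant under the orthogonal group of $C^\perp$. Hence Lemma \ref{formula} gives $\kappa_2(h_e)=f(\tau)|e^\perp|^2$. Evaluating on a torus with $C\perp e$ shows that $f$ is smooth and periodic, and a reflection of $C$ shows that it is even. Finally, $\bar f\geq1/(8b+4)$ by Part 2 and Lemma \ref{gauge}.
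\end{proof}

\begin{remark}\label{involution}
The involution $\iota(x,y)=(x,-y)$ preserves $g$, $h^{(1)}$, $h^{(2)}$ and $W_0$. If $\Lambda'=-\Lambda'$, we may average $W$ over $\iota$. Then $h_e$ is $\iota$-invariant and $f$ is $\pi$-periodic.
\end{remark}

\section{Almost positive curvature on $N\times N$}

We return to an arbitrary $N$. Let $\varphi$ be a height function as in (F3). For a closed geodesic $C$ in a line $\ell$, let $e^\perp$ be the component of $\nabla\varphi$ which is tangent to $\ell$ and normal to $C$. It is parallel along $C$, and it agrees with the vector $e^\perp$ of Section~4 for $e=e(\ell)$.

We regard $e^\perp$ as a section of a vector bundle of rank $d-1$ over $Z_1$. It depends linearly on $\varphi$, and by (F3) it can take any value at any point. By Sard's theorem we can therefore choose $\varphi$ so that $e^\perp$ is transverse to the zero section. Its zero set $Z_1^0\subset Z_1$ is then a closed submanifold of codimension $d-1\geq1$, and a union of tori.

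\begin{theorem}\label{main}
Let $N$ be a simply connected compact rank one symmetric space, and let $b$ be sufficiently large. There are metrics $g_\eps$ on $N\times N$, converging smoothly to $g$ as $\eps\to0$, which have non-negative sectional curvature and whose set of flat planes is exactly $Z_1^0\cup Z_2$. In particular, $N\times N$ admits an almost positively curved metric.
\end{theorem}

Let $h_e$, $a_{ij}$ and $f$ be given by Theorem \ref{sphere} for $\Lambda'=\Lambda\setminus\{-1\}$. The main difficulty in transplanting $h_e$ is that the line through $x$ and $y$ is not defined on the diagonal. The next lemma overcomes this by means of the curvature tensor of $N$.

\begin{lemma}\label{transplant}
There are smooth symmetric $2$-tensors $h$ and $S$ on $M$ such that:
\begin{itemize}
\item[(1)] $h$ vanishes on $T\times T$ and its mixed part is \eqref{mixed}.
\item[(2)] $S$ is positive semidefinite and equals $|e^\perp|^2\sigma_1^2$ on $T\times T$.
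\item[(3)] $h$ and $S$ are negligible along the tori of $Z_2$, and along the regular parts of the tori of $Z_1^0$.
\end{itemize}
\end{lemma}

\begin{proof}
We construct tensors satisfying (1) and (2) on three open sets. On the regular set we take the tensors \eqref{mixed} and $|e^\perp|^2\sigma_1^2$ themselves. Near $\{c=-1\}$ we take $h_{e(\ell)}(\Pi\,\cdot,\Pi\,\cdot)$ and $|\nabla(\varphi|_\ell)\wedge\Pi\,dx|^2$.

Near the diagonal, identify $T_yN$ with $T_xN$ by parallel transport along the shortest geodesic, and put $z=\exp_x^{-1}y=\tau x'$. Consider the tensor on $N$ given by
\[
\Theta(v,U,U',V)=\tfrac43\ip{R(v,U)U'}{V}-\tfrac13\big(\ip vV\ip U{U'}-\ip v{U'}\ip UV\big).
\]
It vanishes when $U'$ and $V$ are proportional. By (F2), $\Theta(\nabla\varphi,x',x',V)=\ip{e^\perp}{V}$. Hence the smooth quadratic form $\Theta(\nabla\varphi,dx_i,z,dx_j)$ vanishes on $T\times T$ and has mixed part $\tau\sigma_i\ip{e^\perp}{dx_j}$. So near the diagonal we can take
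\[
\frac s\tau\sum_{i,j}a_{ij}(c)\,\Theta(\nabla\varphi,dx_i,z,dx_j)\qquad\text{and}\qquad\Theta(\nabla\varphi,dx,dx,\nabla\varphi).
\]
The first is smooth because $s/\tau$ is a smooth function of $|z|^2$. The second is positive semidefinite because $N$ has curvature at least $\frac14$.

We patch these tensors with a partition of unity depending only on $c$. We choose it so that only the first pair is used near the levels in $\Lambda'$, and only the second near $c=-1$. Properties (1) and (2) are preserved.

It remains to check (3), using Proposition \ref{flats}. On a torus of $Z_2$ with $c\in\Lambda'$, the functions $a_{ij}(c)$ and the forms $\sigma_i$ pull back to zero. Each term of $h$ and $S$ contains two such factors. On a torus of $Z_2$ with $c=-1$, the projection $\Pi$ pulls back to zero, and both tensors are quadratic in $\Pi$. On the regular part of a torus of $Z_1^0$, both $e^\perp$ and the projection onto $\nu$ pull back to zero, so $h$ is negligible by (1). There $S$ is negligible by (2).
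\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The tensor $h$ of Lemma \ref{transplant} is admissible. We claim that
\begin{equation}\label{kappa2}
\kappa_2(h)=f(\tau)|e^\perp|^2 .
\end{equation}
Consider a torus $C\times C\subset\ell\times\ell$ at its regular points. The isometry $r_\ell$ fixes the torus pointwise and preserves the foliation. So the connections $D$ and $\nabla$ and the form $H$ respect the splitting of $\nu$ into the parts tangent and normal to $\ell\times\ell$. The mixed part \eqref{mixed} involves only the tangent part. By \eqref{II}, the same is true of $\II_{jk}$ and $\mathcal C_j$. As $\ell\times\ell$ is totally geodesic, Lemma \ref{formula} gives the same value for $h$ on $M$ as for $h_{e(\ell)}$ on $S^d\times S^d$. This proves \eqref{kappa2} at regular points, and hence everywhere.

Since $f-\bar f$ is even and has mean zero, there is a smooth, even, $2\pi$-periodic function $F$ with
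\[
\tfrac12(2b+1)F''=f-\bar f .
\]
It is a smooth function of $c=\cos\tau$, so it defines a smooth function on $M$. The flat metric on a torus has determinant $(2b+1)^{-1}$ in the coordinates $\alpha,\beta$, and $FS$ restricts there to $F(\tau)|e^\perp|^2d\alpha^2$. The first variation of the Gauss curvature is therefore
\[
\kappa_1(FS)=-\tfrac12(2b+1)F''|e^\perp|^2=(\bar f-f)|e^\perp|^2 .
\]
We define
\[
g_\eps=g+\eps h+\eps^2FS,
\]
and denote its sectional curvature by $k_\eps$. By Lemmas \ref{negligible} and \ref{transplant}, both $k_\eps$ and $dk_\eps$ vanish on $Z_2$ and at the regular points of $Z_1^0$. By continuity they vanish on all of $Z_1^0$.

\textbf{Near $Z_2$.} The function $(k_\eps-k_0)/\eps$ is smooth in all variables, including $\eps$, and vanishes to second order along $Z_2$. By Proposition \ref{flats}, for small $\eps$ we get $k_\eps\geq\frac12k_0$ on a fixed neighbourhood of $Z_2$.

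\textbf{Near $Z_1$.} By Lemma \ref{reduction} and \eqref{kappa2}, the minimum of $k_\eps$ on the normal disks is
\[
m_\eps=\eps^2\bar f\,|e^\perp|^2+\eps^3r_\eps ,
\]
where $r_\eps$ is smooth in $(\eps,z)$. Both $m_\eps$ and $|e^\perp|^2$ vanish to second order along $Z_1^0$, and hence so does $r_\eps$. Since $e^\perp$ is transverse to the zero section, $|r_\eps|$ is bounded by a constant times $|e^\perp|^2$, uniformly for small $\eps$. Therefore
\[
m_\eps\geq\tfrac12\eps^2\bar f\,|e^\perp|^2
\]
for small $\eps$. Thus $k_\eps\geq0$ on the tubular neighbourhood of $Z_1$. By the last assertion of Lemma \ref{reduction}, equality holds exactly on $Z_1^0$ when $\eps\neq0$.

Outside these two neighbourhoods $k_0$ has a positive lower bound, so $k_\eps>0$ for small $\eps$. This determines the flat planes of $g_\eps$. The image of $Z_2$ in $M$ lies in finitely many level sets of $c$. The image of $Z_1^0$ is compact and has measure zero, because $\dim Z_1^0<\dim Z_1=\dim M$. The complement of these images is open and dense, and all planes at its points are positively curved.
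\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}\label{ex:spheres}
Let $N=S^n$ with $n\geq2$. Two simple bivectors commute if and only if their planes are equal or orthogonal. Hence $Z_2$ is empty for $n=2$, and $\Lambda=\{0\}$ for $n\geq3$. Any $\varphi=\ip e\cdot$ with $e\neq0$ satisfies the transversality condition. All our constructions are equivariant, so $g_\eps$ is invariant under the stabiliser $\Ogroup(n)$ of $e$.

For $n\geq3$, all planes at $(x,y)$ are positively curved if and only if
\[
\ip xy\neq0\qquad\text{and}\qquad x\wedge y\wedge e\neq0 .
\]
The hypersurface $\ip xy=0$ is the Brieskorn manifold $W_2^{2n-1}$, in the notation of \cite{DL}. For odd $n$ we obtain almost positively curved manifolds with vanishing Euler characteristic in every dimension $2n\geq6$.
\end{example}

\begin{example}
In Example \ref{ex:spheres} we may choose $h_e$ and $f$ as in Remark \ref{involution}, and average $h$ and $S$ over $\iota$. This preserves the properties in Lemma \ref{transplant}, and $F$ is then $\pi$-periodic. So $g_\eps$ descends to an almost positively curved metric on $S^n\times\RP^n$.

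By Synge's theorem \cite{Sy}, a closed orientable even-dimensional manifold of positive curvature is simply connected. For odd $n$, the manifold $S^n\times\RP^n$ therefore has no positively curved metric. Thus an almost positively curved metric cannot always be deformed to a positively curved one in even dimensions. In odd dimensions this was shown by Wilking \cite{Wi}.
\end{example}

\begin{example}
Hsiang and Kleiner \cite{HK} proved that a closed orientable positively curved $4$-manifold with a non-trivial Killing field is homeomorphic to $S^4$ or $\CP^2$. For $n=2$, Example \ref{ex:spheres} gives a metric on $S^2\times S^2$ with an isometric circle action. Its curvature is positive outside the set $x\wedge y\wedge e=0$. So their theorem does not extend to almost positive curvature.
\end{example}

\begin{example}
Let $N=\CP^n$ with $n\geq2$. In terms of unit representatives, $c(x,y)=2|\ip xy|^2-1$. A commuting pair of transvections is conjugate to a pair of multiples of $i(E_{jj}-E_{kk})$ and $i(E_{ll}-E_{mm})$. The index sets $\{j,k\}$ and $\{l,m\}$ are equal, meet in one index, or are disjoint. These cases give respectively $Z_1$, tori with $c=-\frac12$, and tori with $c=-1$. The last case requires $n\geq3$.

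The vector $e^\perp$ vanishes exactly when $C$ is orthogonal to the Killing field $J\nabla\varphi$. Hence $g_\eps$ is positively curved at every regular point $(x,y)$ such that $\dist(x,y)\neq2\pi/3$ and the geodesic through $x$ and $y$ is not orthogonal to $J\nabla\varphi$.
\end{example}

\end{document}
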